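\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\na}{\nabla}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathsf C}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bG}{\overline G}
\newcommand{\bd}{\bar d}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\title{Łojasiewicz inequalities beyond mean field: sharp relaxation of the critical Ising model in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

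\begin{document}
\maketitle

\begin{abstract}
At the critical temperature of the Curie--Weiss model, the log-Sobolev inequality degenerates, but a Łojasiewicz inequality with exponent $2/3$ survives uniformly in the number of spins. We prove that the same inequality holds for the nearest-neighbour Ising model on $\Z^d$, $d\geqslant7$, at its true critical point, uniformly over domains and boundary conditions.

It follows that, along the critical Glauber dynamics and from any initial law, the relative entropy per site is $\mathcal O(t^{-2})$. Started from the all-plus state, the magnetization is of exact order $t^{-1/2}$, and its integral over time diverges like $(\beta_c-\beta)^{-1/2}$ as $\beta\uparrow\beta_c$. These are the non-equilibrium exponents predicted by Landau theory. We also obtain a quartic transport-entropy inequality, and show that the exponents of both inequalities are optimal.
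\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\mu$ be the Gibbs measure of $n$ spins. Along a reversible dynamics, the relative entropy $\cH(\cdot|\mu)$ decreases at a speed given by the Fisher information $\cI(\cdot|\mu)$. Away from phase transitions one expects a log-Sobolev inequality (LSI) $\cH\leqslant C\cI$ with $C$ independent of $n$, and hence exponential relaxation. At a critical point this fails. Monmarché \cite{Mtoy} found what replaces it for the continuous Curie--Weiss model, namely the Łojasiewicz inequality
\begin{equation}\label{eq:intro}
\frac1n\cH(\nu|\mu)\leqslant\Theta\Big(\frac1n\cI(\nu|\mu)\Big),\qquad \Theta(r)=C\max(r,r^{2/3}),
\end{equation}
uniformly in $n$. It yields a decay of the entropy per spin in $t^{-2}$. The relation between such $n$-particle inequalities and their mean-field limits is studied further in \cite{MPL,DGR}.

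The proof of \eqref{eq:intro} in \cite{Mtoy} uses a feature of mean-field models: the spins are independent given one macroscopic variable, whose effective potential is quartic at its minimum. A short-range model has no such variable. It fluctuates on all scales, and its critical temperature is not explicit. Nevertheless, above dimension four, its magnetization is predicted to relax like the solution of
\begin{equation}\label{eq:landau}
\dot m=-(\beta_c-\beta)m-m^3,
\end{equation}
up to constants \cite{HH}. This would give $m(t)\asymp t^{-1/2}$ at $\beta_c$. It would also give a \emph{non-linear relaxation time} $\int_0^\infty m(t)\dd t$ of order $(\beta_c-\beta)^{-1/2}$, much shorter than the linear one $(\beta_c-\beta)^{-1}$, as observed by Rácz \cite{Racz,FisherRacz}.

Rigorous results on lattices give polynomial bounds with non-sharp exponents. In the plane, Lubetzky and Sly \cite{LS} proved that the critical relaxation time is polynomial in the size of the box. For $d\geqslant5$, Bauerschmidt and Dagallier \cite{BD} used the correlation inequality of Ding, Song and Sun \cite{DSS} to bound the log-Sobolev constant by $(\beta_c-\beta)^{-\alpha}$. Their $\alpha$ depends on the amplitude of the susceptibility, and they point out that it is not the expected exponent. Hu \cite{Hu} derived, under assumptions on critical exponents, a polynomial decay of the equilibrium autocorrelation in infinite volume.

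We prove \eqref{eq:intro}, and the two predictions drawn from \eqref{eq:landau}, for the nearest-neighbour Ising model in dimension $d\geqslant7$.

\subsection{Highlights and main contributions}

In this list $d\geqslant 7$, and all constants depend only on $d$.

\begin{enumerate}
\item Theorem~\ref{thm:Loj} states that, for $\beta$ near $\beta_c$, in every finite domain, with every boundary condition and for every law $\nu$,
\[
\frac1n\cH(\nu|\mu)\leqslant C\Big(\frac1n\cI(\nu|\mu)\Big)^{2/3}+C(\beta-\beta_c)_+^2 .
\]
For $\beta\leqslant\beta_c$, it implies that the Ornstein distance between $\nu$ and $\mu$ is at most $C(\cH(\nu|\mu)/n)^{1/4}$ (Corollary~\ref{cor:Tal}).

\item Theorem~\ref{thm:relax} describes the relaxation in the critical region. At $\beta_c$, the entropy per site is at most $Ct^{-2}$ from any initial law. On $\Z^d$, the magnetization started from the all-plus state satisfies
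\[
c\,t^{-1/2}\leqslant m^+_{\beta_c}(t)\leqslant C\,t^{-1/2},\qquad t\geqslant1 .
\]
Above $\beta_c$ it is of order $t^{-1/2}+(\beta-\beta_c)^{1/2}$. Below $\beta_c$ its integral is of order $(\beta_c-\beta)^{-1/2}$.

\item Corollary~\ref{cor:sharp} shows that the exponents $2/3$ and $1/4$ and the rate $t^{-2}$ cannot be improved.

\item The proof has two ingredients. The first is a transport inequality with a defect, valid in every external field (Proposition~\ref{prop:defect}). It plays the role of the quartic potential of the mean-field model. The second is a LSI with constant of order $(\beta_c-\beta)^{-1}$, again in every external field (Proposition~\ref{prop:LSI}). It is obtained by using the randomness of the field produced by stochastic localization, which the method of \cite{BD} discards.
\end{enumerate}

The predictions are expected to hold for all $d\geqslant5$, and we do not reach this range. For $d=5,6$ our upper bounds are polynomial but not sharp, and for $d\leqslant4$ we only get a lower bound (Remark~\ref{rem:dim}). All estimates are up to constants: we do not show that $\sqrt t\,m^+_{\beta_c}(t)$ converges.

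\subsection{Organization}

\begin{itemize}
\item Section~\ref{sec:settings} presents the model, the equilibrium results that we quote and the localization process. It ends with bounds on cumulants in an arbitrary field.
\item Section~\ref{sec:ineq} contains the functional inequalities, first for $\beta<\beta_c$ and then in the critical region.
\item Section~\ref{sec:appli} applies them to the dynamics and proves their optimality.
\end{itemize}

\subsection*{General notations}

The Euclidean norm is $|\cdot|$ and the associated operator norm is $\|\cdot\|$. For $x\in\Z^d$, we set $\jb x=1+|x|_\infty$. The letters $c,C$ denote positive constants that depend only on $d$ and may change from line to line. We write $a\lesssim b$ for $a\leqslant Cb$, and $a\asymp b$ when $a\lesssim b\lesssim a$. An even function $G$ on $\Z^d$ is identified with the matrix $(G(x-y))_{x,y}$, so that $\|G\|\leqslant\sum_x|G(x)|$. The vector of mean spins of a law $\nu$ is $m_\nu$.

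\section{Settings}\label{sec:settings}

\subsection{The model}

Let $\Lambda\subset\Z^d$ be a set of $n$ sites, with adjacency matrix $A$. For $\beta\geqslant0$ and $h\in\R^\Lambda$, the Ising measure on $\{-1,1\}^\Lambda$ is
\[
\mu_{\beta,h}(\sigma)\propto\exp\Big(\frac\beta2\,\sigma\cdot A\sigma+h\cdot\sigma\Big).
\]
We write $\cC_\beta(h)$ for its covariance matrix. The critical inverse temperature of $\Z^d$ is $\beta_c$, and $\beta_c<1/2$. A boundary condition amounts to a field with $|h|_\infty\leqslant2d\beta$, so the condition $|h|_\infty\leqslant2d$ used below covers all of them.

Let $\mu=\mu_{\beta,h}$. Denote by $\sigma^x$ the configuration $\sigma$ flipped at $x$, and set $\na_xf(\sigma)=f(\sigma^x)-f(\sigma)$. The heat-bath Glauber dynamics has generator $\sum_xc_x\na_x$, where $c_x(\sigma)=\mu(\sigma^x)/(\mu(\sigma)+\mu(\sigma^x))$. For $\nu=f\mu$, let
\[
\cH(\nu|\mu)=\mu(f\ln f),\qquad \cI(\nu|\mu)=\frac12\sum_{x}\mu\big(c_x\,\na_xf\,\na_x\ln f\big).
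\]
The law $\nu_t$ of the process at time $t>0$ satisfies $\partial_t\cH(\nu_t|\mu)=-\cI(\nu_t|\mu)$. We also use
\[
\Ent_\mu f=\mu(f\ln f)-\mu(f)\ln\mu(f),\qquad \cD_\mu(g)=\sum_x\mu\big((\na_xg)^2\big).
\]
If $\beta\leqslant1$ and $|h|_\infty\leqslant2d$, then $c_x\geqslant c$ and $\min\mu\geqslant e^{-Cn}$. Since $(a-b)\ln(a/b)\geqslant4(\sqrt a-\sqrt b)^2$, we then have
\begin{equation}\label{eq:trivial}
\cD_\mu(\sqrt f)\lesssim\cI(\nu|\mu),\qquad \cH(\nu|\mu)\lesssim n .
\end{equation}
The Ornstein distance $\bd(\nu,\mu)$ is the minimum, over all couplings, of the expected fraction of sites at which the two configurations differ.

\subsection{Known equilibrium results}\label{subsec:known}

We use the FKG, Griffiths and GHS inequalities \cite{FV}, the monotonicity of the heat-bath dynamics \cite{Liggett}, and the following three groups of results.

\medskip\noindent\emph{(Ding--Song--Sun inequality \cite[Theorem 1.1]{DSS})} For all $h\in\R^\Lambda$, $k\in[0,\infty]^\Lambda$ and $x\in\Lambda$,
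\begin{equation}\label{eq:DSS}
\mu_{\beta,h+k}(\sigma_x)-\mu_{\beta,h-k}(\sigma_x)\leqslant2\mu_{\beta,k}(\sigma_x).
\end{equation}

\noindent\emph{(Two-point function)} For $s\in(0,\beta_c]$, let $G_s(x)$ be the expectation of $\sigma_0\sigma_x$ on $\Z^d$, in zero field, at inverse temperature $\beta_c-\min(s,\beta_c/2)$. For $d\geqslant5$,
\begin{equation}\label{eq:G}
G_s(x)\lesssim\jb x^{2-d},\qquad \sum_xG_s(x)\lesssim\frac1s,\qquad G_s(y)\leqslant G_s(z)\ \text{ if }|y|_\infty\geqslant d|z|_\infty .
\end{equation}
These are the infrared bound \cite{FSS,Sokal}, the mean-field bound on the susceptibility \cite{Aiz,AG} and the Messager--Miracle-Solé inequality \cite{MMS}. By Griffiths' inequality, $G_s(x)\asymp G_s(x')$ when $x$ and $x'$ are neighbours.

\medskip\noindent\emph{(Magnetization)} Let $M(\beta,b)$ be the magnetization on $\Z^d$ in the uniform field $b>0$. For $d\geqslant5$, $b\leqslant1$ and $\beta\in[\beta_c,1]$,
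\begin{equation}\label{eq:M}
M(\beta_c,b)\asymp b^{1/3},\qquad M(\beta,0+)\gtrsim(\beta-\beta_c)^{1/2}.
\end{equation}
The upper bound is from \cite{AF}. The lower bounds, from \cite{ABF}, hold for all $d\geqslant2$.

The GHS inequality gives $\partial_\beta M\leqslant2dM\partial_bM$ on every torus. Integrating along a line and passing to the limit yields the extrapolation principle of \cite{AF,ABF}:
\[
M(\beta',b)\leqslant M\big(\beta,\,b+2d(\beta'-\beta)M(\beta',b)\big)\qquad\text{for }\beta\leqslant\beta'.
\]
With $\beta=\beta_c$, it gives $M(\beta',b)^3\lesssim b+(\beta'-\beta_c)M(\beta',b)$. With $\beta'=\beta_c$ and $b/2$ in place of $b$, it gives $M(\beta,b)\geqslant M(\beta_c,b/2)$ when $\beta_c-\beta\leqslant cb^{2/3}$. Hence, for $b\leqslant1$,
\begin{equation}\label{eq:M2}
M(\beta,b)\lesssim b^{1/3}+(\beta-\beta_c)_+^{1/2},\qquad M(\beta,b)\gtrsim b^{1/3}\ \text{ if }\beta\geqslant\beta_c-cb^{2/3}.
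\end{equation}

\subsection{Stochastic localization}

We use Eldan's stochastic localization \cite{Eldan,CE}, in a form that lowers $\beta$ as does the Polchinski flow of \cite{BD}. Set $K=A+4dI$. This matrix has non-negative entries, and its spectrum lies in $[2d,6d]$. Let $(\xi_r)_{r\geqslant0}$ be a Brownian motion in $\R^\Lambda$ such that $\xi_r$ has covariance $rK$. Given an independent $\sigma\sim\mu=\mu_{\beta,h}$, define
\[
Y_r=rK\sigma+\xi_r,\qquad r\in[0,\beta].
\]
The likelihood of $\sigma$ given $(Y_\tau)_{\tau\leqslant r}$ is $\exp(\sigma\cdot Y_r-\frac r2\sigma\cdot K\sigma)$, and $\sigma\cdot K\sigma=\sigma\cdot A\sigma+4dn$. The conditional law of $\sigma$ is therefore
\[
\mu_r:=\mu_{\beta-r,\,h+Y_r}.
\]
Moreover, for some standard Brownian motion $W$ in the filtration of $Y$,
\begin{equation}\label{eq:SDE}
\dd Y_r=Km_{\mu_r}\dd r+K^{1/2}\dd W_r .
\end{equation}
For $f>0$, let $F_r(y)=\mu_{\beta-r,h+y}(f)$. Then $F_r(Y_r)$ is a martingale and $\na F_r(Y_r)=\Cov_{\mu_r}(f,\sigma)$. Itô's formula and the identity $\E\mu_r=\mu$ give
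\begin{equation}\label{eq:loc}
\Ent_\mu f=\E\,\Ent_{\mu_r}f+\frac12\int_0^r\E\Big[\frac{|K^{1/2}\na F_\tau|^2}{F_\tau}(Y_\tau)\Big]\dd\tau,\qquad \E\,\cD_{\mu_r}=\cD_\mu .
\end{equation}

\subsection{Cumulants in an arbitrary field}

In this section $s\in(0,\beta_c]$, $\beta\in[0,\beta_c-s]$ and $G=G_s$. Let $\kappa_j(x_1,\dots,x_j)$ be the joint cumulant of $\sigma_{x_1},\dots,\sigma_{x_j}$, and define
\begin{align*}
T_3(x_1,x_2,x_3)&=\sum_{v\in\Z^d}G(x_1-v)G(x_2-v)G(x_3-v),\\
T_4(x_1,\dots,x_4)&=\sum_{\{ij|kl\}}\ \sum_{v,v'\in\Z^d}G(x_i-v)G(x_j-v)G(v-v')G(x_k-v')G(x_l-v'),
\end{align*}
where the first sum is over the three pairings of $\{1,2,3,4\}$. The next bounds have the form of the tree-graph inequalities of Aizenman and Newman \cite{AN}. We prove them with the disagreement coupling of van den Berg and Maes \cite{vdBM}.

\begin{lemma}\label{lem:tree}
For all $\Lambda$ and $h\in\R^\Lambda$, the cumulants of $\mu_{\beta,h}$ satisfy
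\[
0\leqslant\kappa_2(x,y)\leqslant G(x-y),\qquad|\kappa_3|\lesssim T_3,\qquad|\kappa_4|\lesssim T_4 .
\]
\end{lemma}

\begin{proof}
Let $\nu$ be $\mu_{\beta,h}$ conditioned on the values of some spins. The remaining spins, which we call free, follow an Ising measure with a modified field. For a free site $v$, write $\nu=p\nu^++(1-p)\nu^-$, where $\nu^\pm=\nu(\cdot|\sigma_v=\pm1)$. Let $\kappa_j^\pm$ be the cumulants of $\nu^\pm$ and $\delta_v\kappa_j=\kappa_j^+-\kappa_j^-$. By FKG, by \eqref{eq:DSS} with $k$ infinite at $v$ and zero elsewhere, and by Griffiths' inequality,
\begin{equation}\label{eq:infl}
0\leqslant\delta_v\kappa_1(y)\leqslant2G(v-y).
\end{equation}
The cumulants of a mixture are
\begin{align}
\kappa_2(y,z)&=p\kappa_2^++(1-p)\kappa_2^-+p(1-p)\,\delta_v\kappa_1(y)\,\delta_v\kappa_1(z),\label{eq:mix2}\\
\kappa_3(y,z,u)&=p\kappa_3^++(1-p)\kappa_3^-+p(1-p)\sum_{\rm cyc}\delta_v\kappa_1(y)\,\delta_v\kappa_2(z,u)\nonumber\\
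&\quad+p(1-p)(1-2p)\,\delta_v\kappa_1(y)\,\delta_v\kappa_1(z)\,\delta_v\kappa_1(u),\label{eq:mix3}
\end{align}
where the sum is over the cyclic permutations of $(y,z,u)$. We have $\kappa_{j+1}(v,\cdot)=\partial_{h_v}\kappa_j$, and only $p$ depends on $h_v$, with $\partial_{h_v}p=2p(1-p)$. This gives the bound on $\kappa_2$. Since $G(0)=1$, it also reduces the two other bounds to
\begin{equation}\label{eq:delta}
|\delta_w\kappa_2(y,z)|\lesssim T_3(w,y,z),\qquad|\delta_w\kappa_3(y,z,u)|\lesssim T_4(w,y,z,u)
\end{equation}
for every such $\nu$ and every free site $w$.

We couple $\nu(\cdot|\sigma_w=1)$ and $\nu(\cdot|\sigma_w=-1)$ by revealing sites one at a time. Initially $w$ and the non-free sites are revealed. As long as possible, choose an unrevealed neighbour $v$ of a site where the two copies disagree. Sample $\sigma_v$ in each copy from its law given the revealed spins of that copy, using the same uniform variable. By FKG the copies remain ordered. When the procedure stops, the Markov property shows that the unrevealed spins have the same conditional law in both copies, and we take them equal.

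The coupling is monotone, so by \eqref{eq:infl} the copies disagree at $v'$ with probability at most $G(w-v')$. Hence the probability that the procedure chooses $v$ is at most
\[
\sum_{v'\sim v}G(w-v')\lesssim G(w-v).
\]
By \eqref{eq:mix2} and \eqref{eq:infl}, a step that reveals $v$ changes the conditional $\kappa_2(y,z)$ of either copy by at most $G(v-y)G(v-z)$ in conditional expectation. At the end, the conditional cumulants of order at least two are the same in both copies. Summing over the steps gives the first bound in \eqref{eq:delta}.

That bound applies to all the conditional measures met by the procedure. By \eqref{eq:mix3}, a step that reveals $v$ thus changes the conditional $\kappa_3(y,z,u)$ by at most $C\sum_{\rm cyc}G(v-y)T_3(v,z,u)$ in conditional expectation. Multiplying by $G(w-v)$ and summing over $v$ gives the second bound.
\end{proof}

Define $\bG_s(x)=\sup\{G_s(y):|y|_\infty\geqslant|x|_\infty/2\}$. By \eqref{eq:G}, $\bG_s(x)\leqslant G_s(z)$, where $z$ is $x/(2d)$ rounded towards zero in each coordinate. Each $z$ arises from at most $(4d)^d$ points $x$, so that
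\begin{equation}\label{eq:Gbar}
\bG_s(x)\lesssim\jb x^{2-d},\qquad\sum_x\bG_s(x)\lesssim\frac1s .
\end{equation}
The next lemma is the only source of the restriction $d\geqslant7$.

\begin{lemma}\label{lem:reg}
Let $d\geqslant7$.
\begin{enumerate}
\item The function $h\mapsto\cC_\beta(h)_{xy}$ is Lipschitz for the Euclidean norm, with constant at most $Cs^{-1/4}\bG_s(x-y)$.
\item For $a\in\R^\Lambda$, the function $V(h)=a\cdot\cC_\beta(h)a$ satisfies
\[
\sum_{z,u}\jb{z-u}^{5/2-d}\,\sup_h|\partial_z\partial_uV(h)|\lesssim s^{-3}|a|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The usual convolution estimates and \eqref{eq:G} give $G^{*2}(x)\lesssim\jb x^{4-d}$ and $G^{*3}(x)\lesssim\jb x^{6-d}\leqslant\jb x^{-1}$. Splitting the following sum at $|x|_\infty=s^{-1/2}$,
\[
|G^{*2}|^2=\sum_xG(x)G^{*3}(x)\lesssim\sum_{|x|_\infty\leqslant s^{-1/2}}\jb x^{1-d}+s^{1/2}\sum_xG(x)\lesssim s^{-1/2}.
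\]
Every $v$ is at distance at least $|x-y|_\infty/2$ from $x$ or from $y$. Therefore
\[
T_3(x,y,z)\leqslant\bG_s(x-y)\big(G^{*2}(z-x)+G^{*2}(z-y)\big).
\]
Since $\partial_z\cC_\beta(h)_{xy}=\kappa_3(x,y,z)$, the first item follows from Lemma~\ref{lem:tree}.

For the second item, let $Q=G^{*2}*\jb\cdot^{5/2-d}$. This function is bounded, because $(d-4)+(d-5/2)>d$. Let $\psi(v)=\sum_xG(v-x)|a_x|$, so that $|\psi|\lesssim|a|/s$. By the bound on $\kappa_4$, the sum to be estimated is at most a constant times
\[
\sum_{v,v'}\psi(v)^2G(v-v')Q(0)+2\sum_{v,v'}\psi(v)\psi(v')G(v-v')Q(v-v')\lesssim\frac{|\psi|^2}s .\qedhere
\]
\end{proof}

\section{Functional inequalities}\label{sec:ineq}

\subsection{Motivations and overview}

We will prove the Łojasiewicz inequality by running the localization for a time of order $\delta$. Section~\ref{subsec:defect} shows that this retains a fixed fraction of the entropy, up to an error of order $\delta^2n$. The localized measure is subcritical by a margin $\delta$, so its entropy is controlled by a LSI. If the constant of that LSI is of order $\delta^{-\alpha}$, optimizing in $\delta$ gives the exponent $2/(2+\alpha)$. We therefore need $\alpha=1$, in every external field.

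The exponent $\alpha$ is governed by the coefficient of $1/r$ in the bound on the covariance of $\mu_r$. The worst-case bound of Lemma~\ref{lem:tree} gives $C/r$, and this is why the exponent of \cite{BD} is not sharp. But the field of $\mu_r$ contains a Gaussian noise. Section~\ref{subsec:mean} shows that averaging over it restores the coefficient $1$, whatever the rest of the field is. Section~\ref{subsec:LSI} shows that the fluctuations around this average cost only a constant factor.

Random fields and localization were combined in \cite{AEGP} for a different purpose. Maximum principles in the external field appear in the recent proofs of \eqref{eq:DSS} in \cite{ABBD,Ho}.

\subsection{Covariance in a Gaussian field}\label{subsec:mean}

\begin{proposition}\label{prop:mean}
Let $d\geqslant7$, $r\in(0,\beta_c]$ and $\beta\in[0,\beta_c-r]$. For all $\Lambda$ and $h\in\R^\Lambda$,
\[
\big\|K^{1/2}\,\E[\cC_\beta(h+\xi_r)]\,K^{1/2}\big\|\leqslant\frac1r+Cr^{-7/8}.
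\]
\end{proposition}

\begin{proof}
Let $r_0$ be a small constant. For $r>r_0$ the claim follows from $\|\cC_\beta\|\lesssim1/r_0$, so assume that $r\leqslant r_0$. Fix a unit vector $e$ and set $a=K^{1/2}e$. For $\tau\in(0,r]$, let $\Phi_\tau(h)$ be the logarithm of the partition function at inverse temperature $\beta+r-\tau\leqslant\beta_c-\tau$. Lemmas~\ref{lem:tree} and~\ref{lem:reg} apply to this model with $s=\tau$. Write
\[
m=\na\Phi_\tau,\qquad\cC=\na^2\Phi_\tau,\qquad V=a\cdot\cC a,\qquad U(\tau,h)=\E\,V(h+\xi_\tau).
\]
We have to bound $U(r,h)$.

\medskip\noindent\emph{(Step 1: two identities)} Since $\sigma_x^2=1$,
\[
\partial_\tau\Phi+\tfrac12\tr(K\na^2\Phi)=-\tfrac12m\cdot Km+2dn,\qquad\Delta\Phi=n-|m|^2 .
\]
Differentiate twice in the direction $a$, evaluate at $h+\xi_\tau$ and take expectations. Using $\cC a\cdot K\cC a=|K^{1/2}\cC K^{1/2}e|^2\geqslant V^2$ and Jensen's inequality, we get
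\begin{equation}\label{eq:two}
\partial_\tau U\leqslant-U^2-\E[Km\cdot\na V],\qquad-\Delta U=2\E|\cC a|^2+2\E[m\cdot\na V].
\end{equation}

\noindent\emph{(Step 2: the drift terms at a maximum)} The function $U$ and its derivatives are averages of polynomials in the moments of an Ising measure. They thus extend continuously to $h\in[-\infty,\infty]^\Lambda$. Derivatives in an infinite coordinate vanish, since they are cumulants involving a deterministic spin. So $U(\tau,\cdot)$ attains its maximum on this compact set, and at a maximizer $h$ we have $\na U=0$ and $\na^2U\leqslant0$. Let $S=-\Delta U$ at this point, which is the trace norm of $\na^2U$. We claim that
\begin{equation}\label{eq:drift}
\big|\E[Bm\cdot\na V]\big|\lesssim\tau^{1/2}S+\tau^{-15/8}\qquad\text{for }B\in\{I,K\}.
\end{equation}

Since $\E\na V=0$, the expectation in \eqref{eq:drift} is a sum of covariances. Let $\xi=\xi_\tau$, let $\xi'$ be an independent copy of it, and set $\xi^\theta=\theta\xi+\sqrt{1-\theta^2}\,\xi'$. The Gaussian covariance formula gives
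\[
\E[Bm\cdot\na V]=\tau\int_0^1\E\,\tr\big(B\,\cC(h+\xi^\theta)\,K\,\na^2V(h+\xi)\big)\dd\theta .
\]
Let $P$ be the deterministic matrix obtained from $\E\,\cC(h+\xi)$ by keeping only the entries with $|z-u|_\infty\leqslant\tau^{-1/4}$. Write $\cC(h+\xi^\theta)=P+R$.

By \eqref{eq:G}, the row sums of $P$ are at most $C\tau^{-1/2}$. Its contribution is therefore
\[
\tau\,|\tr(BPK\,\na^2U)|\leqslant\tau\|BPK\|\,S\lesssim\tau^{1/2}S .
\]
For $R$, the Gaussian Poincaré inequality, the first item of Lemma~\ref{lem:reg} and \eqref{eq:Gbar} give
\[
\E|R_{zu}|\lesssim\big(\tau^{1/4}+\mathbf 1_{|z-u|_\infty>\tau^{-1/4}}\big)\jb{z-u}^{2-d}\lesssim\tau^{1/8}\jb{z-u}^{5/2-d}.
\]
The same bound holds for the entries of $BRK$, because $B$ and $K$ have bounded entries and range at most one. By the second item of Lemma~\ref{lem:reg}, the contribution of $R$ is at most $C\tau\cdot\tau^{1/8}\cdot\tau^{-3}$. This proves \eqref{eq:drift}.

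\medskip\noindent\emph{(Step 3: conclusion)} Since $|\cC a|\lesssim1/\tau$, the second relation in \eqref{eq:two} and \eqref{eq:drift} give $S\lesssim\tau^{-2}+\tau^{1/2}S$. If $r_0$ is small enough, then $S\lesssim\tau^{-2}$. The first relation now shows that, at every maximizer of $U(\tau,\cdot)$,
\begin{equation}\label{eq:riccati}
\partial_\tau U\leqslant-U^2+C_1\tau^{-15/8},
\end{equation}
with $C_1$ depending only on $d$. The function $w(\tau)=1/\tau+C_1\tau^{-7/8}$ satisfies $w'>-w^2+C_1\tau^{-15/8}$. For small $\tau$ we have $\max_hU<w$, because $U\leqslant6dn$. At a first time where $\max_hU=w$, a maximizer would satisfy $\partial_\tau U\geqslant w'$, contradicting \eqref{eq:riccati}. Thus $U(r,h)\leqslant w(r)$.
\end{proof}

\subsection{Subcritical region: contraction}\label{subsec:LSI}

\begin{proposition}\label{prop:LSI}
Let $d\geqslant7$ and $\beta=\beta_c-\varepsilon$ with $\varepsilon\in(0,\beta_c]$. For all $\Lambda$, $h\in\R^\Lambda$ and $f\geqslant0$, the measure $\mu=\mu_{\beta,h}$ satisfies
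\[
\Ent_\mu f\lesssim\frac1\varepsilon\,\cD_\mu(\sqrt f).
\]
\end{proposition}

The first step of the proof is taken from \cite{BD}. The second is the martingale method of \cite{CHL}, applied to the flow \eqref{eq:SDE} as in \cite{MS}.

\begin{proof}
By continuity we may assume that $f>0$.

\medskip\noindent\emph{(Step 1: the product measure)} At time $r=\beta$, the localized measure $\mu_\beta$ is a product. The LSI for product Bernoulli measures, which is uniform in their parameters, gives
\begin{equation}\label{eq:prod1}
\E\,\Ent_{\mu_\beta}f\lesssim\cD_\mu(\sqrt f).
\end{equation}
Let $p=\mu_\beta(\sigma_x=1)$, and let $f^\pm$ be $f$ with $\sigma_x$ set to $\pm1$. Then $\partial_xF_\beta=2p(1-p)\mu_\beta(f^+-f^-)$. Factor $f^+-f^-$ as a difference of two squares. The Cauchy--Schwarz inequality and $p(1-p)\mu_\beta(f^++f^-)\leqslant F_\beta$ yield $(\partial_xF_\beta)^2\leqslant2F_\beta\,\mu_\beta((\na_x\sqrt f)^2)$. Hence $g=\na F_\beta/\sqrt{F_\beta}$ satisfies
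\begin{equation}\label{eq:prod2}
\E|g(Y_\beta)|^2\leqslant2\cD_\mu(\sqrt f).
\end{equation}

\noindent\emph{(Step 2: the Jacobian of the flow)} Write $\cC^\tau=\cC_{\beta-\tau}(h+Y_\tau)$. The derivative of $Y_\beta$ with respect to $Y_r$ along \eqref{eq:SDE} is
\[
J_r=\sum_{j\geqslant0}\int_{r<\tau_1<\dots<\tau_j<\beta}K\cC^{\tau_j}\cdots K\cC^{\tau_1}\,\dd\tau_1\cdots\dd\tau_j .
\]
Differentiating $F_r(y)=\E[F_\beta(Y_\beta)|Y_r=y]$ and using the Cauchy--Schwarz inequality,
\[
\E\Big[\frac{|\na F_r|^2}{F_r}(Y_r)\Big]\leqslant\E\big|J_r^Tg(Y_\beta)\big|^2 .
\]
We will show that, for every deterministic vector $g$,
\begin{equation}\label{eq:J}
\E\big[|J_r^Tg|^2\,\big|\,Y_\beta\big]^{1/2}\lesssim\frac{|g|}{\varepsilon+r}.
\end{equation}
Since $\int_0^\beta(\varepsilon+r)^{-2}\dd r\leqslant1/\varepsilon$, the proposition then follows from \eqref{eq:loc}, \eqref{eq:prod1} and \eqref{eq:prod2}. From now on, all expectations and $L^p$ norms are conditional on $Y_\beta$.

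\medskip\noindent\emph{(Step 3: one factor)} The bridge $Y_\tau-\frac\tau\beta Y_\beta=\xi_\tau-\frac\tau\beta\xi_\beta$ is independent of $Y_\beta$. So $h+Y_\tau$ is a deterministic field plus a centred Gaussian field of covariance $\tau(1-\tau/\beta)K$. Set $s=\varepsilon+\tau$. Then
\[
\|K^{1/2}\,\E[\cC^\tau]\,K^{1/2}\|\leqslant\lambda(\tau):=
\begin{cases}
1/\tau+C\tau^{-7/8}&\text{if }\varepsilon<\tau<\beta/2,\\
C/s&\text{otherwise.}
\end{cases}
\]
The second case is Lemma~\ref{lem:tree}. The first is Proposition~\ref{prop:mean} with variance $\tau(1-\tau/\beta)$, whose inverse is $1/\tau+1/(\beta-\tau)$; note that $\beta\geqslant\beta_c/2$ in this case. We have
\begin{equation}\label{eq:lambda}
\lambda(\tau)\asymp\frac1s,\qquad\exp\Big(\int_r^\beta\lambda\Big)\lesssim\frac1{\varepsilon+r}.
\end{equation}
By Gaussian concentration and the first item of Lemma~\ref{lem:reg}, for $p\geqslant2$,
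\[
\|\cC^\tau_{xy}\|_{L^p}\leqslant R^{\tau,p}_{xy}:=\E[\cC^\tau_{xy}]+C\sqrt p\,s^{1/4}\bG_s(x-y).
\]
By \eqref{eq:Gbar} and \eqref{eq:lambda}, this deterministic matrix satisfies
\begin{equation}\label{eq:R}
\|K^{1/2}R^{\tau,p}K^{1/2}\|\leqslant\lambda(\tau)\big(1+C\sqrt p\,s^{1/4}\big).
\end{equation}

\noindent\emph{(Step 4: products)} Fix $\tau_1<\dots<\tau_j$, and let
\[
s_i=\varepsilon+\tau_i,\qquad Z=\sum_{i=1}^js_i^{1/4},\qquad p_i=2Zs_i^{-1/4}.
\]
Then $p_i\geqslant2$ and $\sum_i1/p_i=1/2$. Expand the entries of $K\cC^{\tau_j}\cdots K\cC^{\tau_1}$ as sums of products. As $K$ has non-negative entries, the inequalities of Minkowski and Hölder bound their $L^2$ norms by the entries of $KR^{\tau_j,p_j}\cdots KR^{\tau_1,p_1}$. Conjugating by $K^{1/2}$ and using \eqref{eq:R}, we obtain
\[
\E\big[|(K\cC^{\tau_j}\cdots K\cC^{\tau_1})^Tg|^2\big]^{1/2}\leqslant\sqrt3\,|g|\prod_{i=1}^j\lambda(\tau_i)\big(1+C\sqrt Z\,s_i^{1/8}\big).
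\]
If $N\geqslant1$ is an integer with $N-1\leqslant Z\leqslant N$, the product is at most
\[
e^{1-N}\prod_{i=1}^j\lambda(\tau_i)\big(1+C\sqrt N\,s_i^{1/8}\big)e^{s_i^{1/4}}.
\]
We bound it by the sum of these expressions over all $N\geqslant1$. Integrating in the $\tau_i$ and summing over $j$ gives
\begin{align*}
\E\big[|J_r^Tg|^2\big]^{1/2}
&\lesssim|g|\sum_{N\geqslant1}e^{-N}\exp\Big(\int_r^\beta\lambda(\tau)\big(1+C\sqrt N\,s^{1/8}\big)e^{s^{1/4}}\dd\tau\Big)\\
&\leqslant|g|\exp\Big(\int_r^\beta\lambda\Big)\sum_{N\geqslant1}e^{-N+C\sqrt N}.
\end{align*}
The second line uses $s\leqslant1$ and $\int_0^\beta\lambda(\tau)s^{1/8}\dd\tau\lesssim1$. With \eqref{eq:lambda}, this proves \eqref{eq:J}.
\end{proof}

\subsection{Critical region: coercivity with a defect}\label{subsec:defect}

At $\beta_c$ the covariance is not bounded uniformly in $\Lambda$. The next inequality says that it may be treated as if it were of size $1/\delta$, at the price of an entropy $\delta^2$ per site. It corresponds to the bound $m^2\leqslant(m^4+\delta^2)/\delta$ for the Landau potential $m^4$.

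\begin{proposition}\label{prop:defect}
Let $d\geqslant5$, $\delta\in(0,1]$ and $\beta\in[0,\beta_c+\delta]$. For all $\Lambda$, $h\in\R^\Lambda$ and $\nu$, the measure $\mu=\mu_{\beta,h}$ satisfies
\[
|m_\nu-m_\mu|^2\lesssim\frac1\delta\big(\cH(\nu|\mu)+\delta^2n\big).
\]
\end{proposition}

\begin{proof}
For a field $k$, let $m(k)$ be the vector of mean spins of $\mu_{\beta,k}$. Set $b=\delta^{3/2}$. By \eqref{eq:M2} and Griffiths' inequality, $m_x(b\mathbf 1)\leqslant M(\beta,b)\lesssim\delta^{1/2}$. By GHS, $m_x$ is concave along non-negative directions on $\R_+^\Lambda$. Since $m_x(0)=0$, this gives
\[
\sum_y\cC_\beta(b\mathbf 1)_{xy}\leqslant\frac{m_x(b\mathbf 1)}b\lesssim\frac1\delta .
\]
It also gives $m(k)\leqslant m(b\mathbf 1+k)\leqslant m(b\mathbf 1)+\cC_\beta(b\mathbf 1)k$ coordinatewise, for $k\in\R_+^\Lambda$. Therefore
\begin{equation}\label{eq:km}
k\cdot m(k)\lesssim\sqrt{\delta n}\,|k|+\frac{|k|^2}\delta\lesssim\frac{|k|^2}\delta+\delta^2n .
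\end{equation}

Let $L(a)=\ln\mu(e^{a\cdot(\sigma-m_\mu)})$, a non-negative convex function on $\R^\Lambda$. For $k\in\R_+^\Lambda$, \eqref{eq:DSS} yields
\[
L(k)+L(-k)=\int_0^1k\cdot\big(m(h+\theta k)-m(h-\theta k)\big)\dd\theta\leqslant2\,k\cdot m(k).
\]
Split a general $a$ into its positive and negative parts. By convexity and \eqref{eq:km},
\[
L(a)\leqslant\tfrac12L(2a_+)+\tfrac12L(-2a_-)\leqslant C_2\Big(\frac{|a|^2}\delta+\delta^2n\Big).
\]
The entropy inequality reads $a\cdot(m_\nu-m_\mu)\leqslant\cH(\nu|\mu)+L(a)$. Taking $a=\delta(m_\nu-m_\mu)/(2C_2)$ concludes the proof.
\end{proof}

\subsection{Critical region: contraction}

From now on,
\begin{equation}\label{eq:range}
d\geqslant7,\qquad|\beta-\beta_c|\leqslant\frac{\beta_c}4,\qquad\varepsilon=(\beta_c-\beta)_+,\qquad\eta=(\beta-\beta_c)_+ .
\end{equation}

\begin{theorem}\label{thm:Loj}
Assume \eqref{eq:range}. There is $C$, depending only on $d$, such that for every finite $\Lambda\subset\Z^d$, every field with $|h|_\infty\leqslant2d$ and every law $\nu$, the measure $\mu=\mu_{\beta,h}$ satisfies
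\begin{equation}\label{eq:Loj}
\frac1n\cH(\nu|\mu)\leqslant C\Big(\frac1n\cI(\nu|\mu)\Big)^{2/3}+C\eta^2 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\delta\in(0,\beta_c/4]$ with $\delta\geqslant\eta$, so that $2\delta\leqslant\beta$. Write $\nu=f\mu$ and suppose first that $f>0$. Let $\nu^r=f\mu_r/\mu_r(f)$ and $E(r)=\E\,\Ent_{\mu_r}f$. We have $\na F_r(Y_r)=\mu_r(f)(m_{\nu^r}-m_{\mu_r})$ and $\Ent_{\mu_r}f=\mu_r(f)\cH(\nu^r|\mu_r)$. By \eqref{eq:loc} and Proposition~\ref{prop:defect} applied to $\mu_r$,
\[
-E'(r)\lesssim\E\big[\mu_r(f)\,|m_{\nu^r}-m_{\mu_r}|^2\big]\lesssim\frac1\delta\big(E(r)+\delta^2n\big).
\]
Grönwall's lemma on $[0,2\delta]$ gives $E(0)\lesssim E(2\delta)+\delta^2n$.

The measure $\mu_{2\delta}$ has inverse temperature $\beta-2\delta\leqslant\beta_c-\delta$. Proposition~\ref{prop:LSI} and \eqref{eq:loc} thus give $E(2\delta)\lesssim\cD_\mu(\sqrt f)/\delta$. Hence
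\[
\cH(\nu|\mu)\lesssim\frac1\delta\cD_\mu(\sqrt f)+\delta^2n .
\]
By continuity this holds for all $\nu$. With $I=\cI(\nu|\mu)/n$, \eqref{eq:trivial} turns it into $\cH(\nu|\mu)/n\lesssim I/\delta+\delta^2$.

If $0<I^{1/3}\leqslant\beta_c/4$, choose $\delta=\max(\eta,I^{1/3})$. If $I$ is larger, \eqref{eq:Loj} follows from $\cH(\nu|\mu)\lesssim n$. If $I=0$, then $\nu=\mu$.
\end{proof}

As in the theorem of Otto and Villani \cite{OV}, and its degenerate version in \cite{Mtoy}, a transport inequality follows by integrating the speed of the flow. Along the dynamics we write
\[
H(t)=\frac1n\cH(\nu_t|\mu),\qquad I(t)=\frac1n\cI(\nu_t|\mu)=-H'(t).
\]

\begin{lemma}\label{lem:speed}
For all $t\geqslant0$, $\ \bd(\nu_0,\nu_t)\leqslant\int_0^t\sqrt{I(\tau)}\,\dd\tau$.
\end{lemma}

\begin{proof}
Let $\nu_t=f\mu$, and let $\varphi$ satisfy $|\na_x\varphi|\leqslant1$ for all $x$. By reversibility,
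\[
|\partial_t\nu_t(\varphi)|\leqslant\frac12\sum_x\mu(c_x|\na_xf|),\qquad\mu\Big(c_x\,\frac{f(\sigma)+f(\sigma^x)}2\Big)=\mu(c_xf)\leqslant1 .
\]
The inequality $(a-b)^2\leqslant\frac{a+b}2(a-b)\ln(a/b)$ and Cauchy--Schwarz then give $|\partial_t\nu_t(\varphi)|\leqslant n\sqrt{I(t)}$. We conclude by Kantorovich duality.
\end{proof}

\begin{corollary}\label{cor:Tal}
In the setting of Theorem~\ref{thm:Loj}, if $\beta\leqslant\beta_c$, then for every law $\nu$,
\begin{equation}\label{eq:Tal}
\bd(\nu,\mu)^4\lesssim\frac1n\cH(\nu|\mu).
\end{equation}
\end{corollary}

\begin{proof}
Start the dynamics from $\nu$. By \eqref{eq:Loj}, $\sqrt I=I/\sqrt I\lesssim-H'H^{-3/4}$ as long as $H>0$. Integrating and letting $t\to\infty$ in Lemma~\ref{lem:speed} gives $\bd(\nu,\mu)\lesssim H(0)^{1/4}$.
\end{proof}

\section{Application to the relaxation near the critical temperature}\label{sec:appli}

Let $m^+_\beta(t)$ be the expectation of $\sigma_0$ at time $t$ for the heat-bath dynamics on $\Z^d$, in zero field, started from the all-plus configuration. By monotonicity and symmetry, $m^+_\beta(t)$ is also the probability that the dynamics started from all plus and from all minus disagree at a given site under the monotone coupling. It therefore bounds the probability of disagreement for any two initial conditions.

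\begin{theorem}\label{thm:relax}
Assume \eqref{eq:range}. There is $c>0$, depending only on $d$, such that the following holds.
\begin{enumerate}
\item \emph{(Decay of the entropy)} For every finite $\Lambda$, every field with $|h|_\infty\leqslant2d$, every initial law and every $t>0$,
\[
\frac1n\cH(\nu_t|\mu_{\beta,h})\lesssim\frac{e^{-c\varepsilon t}}{t^2}+\eta^2 .
\]
\item \emph{(Decay of the magnetization)} For all $t\geqslant1$,
\[
m^+_\beta(t)\lesssim\frac{e^{-c\varepsilon t}}{\sqrt t}+\sqrt\eta,\qquad\text{and}\qquad m^+_\beta(t)\gtrsim\frac1{\sqrt t}+\sqrt\eta\quad\text{if }\varepsilon t\leqslant c .
\]
In particular, $m^+_{\beta_c}(t)\asymp t^{-1/2}$.
\item \emph{(Non-linear relaxation time)} If $\beta<\beta_c$, then $\int_0^\infty m^+_\beta(t)\,\dd t\asymp(\beta_c-\beta)^{-1/2}$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{(Proof of item 1.)} The function $H$ is non-increasing. By \eqref{eq:Loj}, $H'\leqslant-cH^{3/2}$ as long as $H\geqslant2C\eta^2$. Hence $H(t)\lesssim t^{-2}+\eta^2$. If $\varepsilon>0$, Proposition~\ref{prop:LSI} and \eqref{eq:trivial} give $H'\leqslant-c\varepsilon H$, so that $H(t)\leqslant e^{-c\varepsilon t/2}H(t/2)$.

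\medskip\noindent\emph{(Proof of item 2.)} Let $\Lambda$ be a cube with free boundary conditions and $\mu=\mu_{\beta,0}$. For a law $\nu$, write $\bar m(\nu)=\frac1n\sum_x\nu(\sigma_x)$. Let $\nu_t^+$ be the law of the dynamics started from all plus. By finite speed of propagation, $\bar m(\nu_t^+)\to m^+_\beta(t)$ as $\Lambda\uparrow\Z^d$.

Since $m_\mu=0$, we have $\bar m(\nu)^2\leqslant|m_\nu-m_\mu|^2/n$. Apply Proposition~\ref{prop:defect} with $\delta=\max(\eta,(\cH(\nu|\mu)/n)^{1/2})$. This gives
\begin{equation}\label{eq:mH}
|\bar m(\nu)|\lesssim\Big(\frac1n\cH(\nu|\mu)\Big)^{1/4}+\sqrt\eta,
\end{equation}
the bound being trivial if $\delta=0$ or $\delta>1$. The upper bound on $m^+_\beta$ follows from \eqref{eq:mH} and item 1.

For the lower bound, let $b\in(0,1]$ and run the zero-field dynamics from $\nu_0=\mu_{\beta,b\mathbf 1}$. By Jensen's inequality,
\begin{equation}\label{eq:Hb}
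\frac1n\cH(\nu_0|\mu)=b\,\bar m(\nu_0)-\frac1n\ln\mu\big(e^{b\sum_x\sigma_x}\big)\leqslant b\,\bar m(\nu_0).
\end{equation}
Lemma~\ref{lem:speed} and Cauchy--Schwarz give $\bd(\nu_0,\nu_t)\leqslant\sqrt{tH(0)}$. By monotonicity,
\[
\bar m(\nu_t^+)\geqslant\bar m(\nu_t)\geqslant\bar m(\nu_0)-2\sqrt{t\,b\,\bar m(\nu_0)}.
\]
As $\Lambda\uparrow\Z^d$, $\bar m(\nu_0)$ converges to $M(\beta,b)$. Therefore
\[
m^+_\beta(t)\geqslant\tfrac12M(\beta,b)\qquad\text{whenever}\qquad M(\beta,b)\geqslant16\,tb .
\]
By \eqref{eq:M2}, there is $c_1\in(0,1]$ such that $M(\beta,b)\geqslant c_1b^{1/3}$ when $\varepsilon\leqslant c_1b^{2/3}$. The choice $b=(c_1/(16t))^{3/2}$ gives $m^+_\beta(t)\gtrsim t^{-1/2}$ for $\varepsilon t\leqslant c_1^2/16$.

Finally, the plus state on $\Z^d$ is stationary and is dominated by the all-plus configuration. So $m^+_\beta(t)\geqslant M(\beta,0+)\gtrsim\sqrt\eta$ by \eqref{eq:M}.

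\medskip\noindent\emph{(Proof of item 3.)} Integrate the bounds of item 2. For $t\leqslant1$, use $e^{-t}\leqslant m^+_\beta(t)\leqslant1$, where $e^{-t}$ is the probability that the origin has not been updated.
\end{proof}

We end with the optimality of the exponents. As in the Curie--Weiss model \cite{Mtoy}, the inequalities are saturated by equilibrium states in a small uniform field.

\begin{corollary}\label{cor:sharp}
Let $d\geqslant7$, and consider the measures $\mu=\mu_{\beta_c,0}$ on cubes with free boundary conditions.
\begin{enumerate}
\item Let $\Theta,\Psi$ be non-decreasing functions such that, for all cubes and all laws $\nu$,
\[
\Psi\big(\bd(\nu,\mu)\big)\leqslant\frac1n\cH(\nu|\mu)\leqslant\Theta\Big(\frac1n\cI(\nu|\mu)\Big).
\]
Then $\Theta(r)\gtrsim r^{2/3}$ and $\Psi(r)\lesssim r^4$ for $0<r\leqslant c$.
\item For $t\geqslant1$, the dynamics started from all plus satisfies
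\[
\liminf_{\Lambda\uparrow\Z^d}\frac1n\cH(\nu_t^+|\mu)\gtrsim t^{-2}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Let $b\in(0,1]$ and $\nu=\mu_{\beta_c,b\mathbf 1}=f\mu$. By \eqref{eq:M}, $\bar m(\nu)\asymp b^{1/3}$ when the cube is large enough. Hence $\bd(\nu,\mu)\gtrsim b^{1/3}$. By \eqref{eq:mH} and \eqref{eq:Hb}, $\cH(\nu|\mu)/n\asymp b^{4/3}$. Moreover $|\na_x\ln f|=2b$ and $|\na_xf(\sigma)|\leqslant2b(f(\sigma)+f(\sigma^x))$, so that $\cI(\nu|\mu)/n\leqslant4b^2$. Thus $\Theta(4b^2)\gtrsim b^{4/3}$ and $\Psi(cb^{1/3})\lesssim b^{4/3}$, which is the first item.

The second item follows from \eqref{eq:mH} and the lower bound on $m^+_{\beta_c}$.
\end{proof}

\begin{remark}\label{rem:dim}
The lower bound $m^+_{\beta_c}(t)\gtrsim t^{-1/2}$ uses only $M(\beta_c,b)\gtrsim b^{1/3}$, and so it holds for every $d\geqslant2$.

For $d=5,6$, Proposition~\ref{prop:LSI} can be replaced by the LSI of \cite{BD}, which holds in every field with constant $C\varepsilon^{-\alpha}$ for some $\alpha=\alpha(d)$. The proofs above then give \eqref{eq:Loj} at $\beta_c$ with exponent $2/(2+\alpha)$, as well as $H(t)\lesssim t^{-2/\alpha}$ and $m^+_{\beta_c}(t)\lesssim t^{-1/(2\alpha)}$. The sharp exponents in these two dimensions would follow from Proposition~\ref{prop:LSI}, but Lemma~\ref{lem:tree} is too weak to prove it there.
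\end{remark}

\begin{thebibliography}{99}\small

\bibitem{ABBD} O. Abdelghani, R. Bauerschmidt, T. Bodineau and B. Dagallier. The Ding--Song--Sun inequality for a class of even ferromagnets. arXiv:2609.08980.

\bibitem{Aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86, 1982.

\bibitem{ABF} M. Aizenman, D. J. Barsky and R. Fernández. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem{AF} M. Aizenman and R. Fernández. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44, 1986.

\bibitem{AG} M. Aizenman and R. Graham. On the renormalized coupling constant and the susceptibility in $\varphi^4_4$ field theory and the Ising model in four dimensions. \emph{Nucl. Phys. B} 225, 1983.

\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.

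\bibitem{BD} R. Bauerschmidt and B. Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2202.02301.

\bibitem{vdBM} J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. \emph{Ann. Probab.} 22, 1994.

\bibitem{CHL} M. Capitaine, E. P. Hsu and M. Ledoux. Martingale representation and a simple proof of logarithmic Sobolev inequalities on path spaces. \emph{Electron. Commun. Probab.} 2, 1997.

\bibitem{CE} Y. Chen and R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. \emph{FOCS}, 2022.

\bibitem{DGR} M. G. Delgadino, R. S. Gvalani and M. Rosenzweig. The mean-field limit of the log Sobolev constant. arXiv:2612.41399.

\bibitem{DSS} J. Ding, J. Song and R. Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023. arXiv:2107.09243.

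\bibitem{AEGP} A. El Alaoui, R. Eldan, R. Gheissari and A. Piana. Fast relaxation of the random field Ising dynamics. Preprint, 2023.

\bibitem{Eldan} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.

\bibitem{FisherRacz} M. E. Fisher and Z. Rácz. Scaling theory of nonlinear critical relaxation. \emph{Phys. Rev. B} 13, 1976.

\bibitem{FV} S. Friedli and Y. Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{FSS} J. Fröhlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50, 1976.

\bibitem{Ho} F.-H. Ho. The Ding--Song--Sun inequality via a maximum principle. arXiv:2609.10528.

\bibitem{HH} P. C. Hohenberg and B. I. Halperin. Theory of dynamic critical phenomena. \emph{Rev. Mod. Phys.} 49, 1977.

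\bibitem{Hu} H. Hu. Polynomial rate of relaxation for the Glauber dynamics of infinite-volume critical Ising model. arXiv:2410.23974.

\bibitem{Liggett} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{LS} E. Lubetzky and A. Sly. Critical Ising on the square lattice mixes in polynomial time. \emph{Comm. Math. Phys.} 313, 2012.

\bibitem{MMS} A. Messager and S. Miracle-Solé. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17, 1977.

\bibitem{MS} D. Mikulincer and Y. Shenfeld. The Brownian transport map. \emph{Probab. Theory Related Fields} 190, 2024.

\bibitem{Mtoy} P. Monmarché. Free energy Wasserstein gradient flow and their particle counterparts: toy model, (degenerate) PL inequalities and exit times. arXiv:2510.16506.

\bibitem{MPL} P. Monmarché. Equivalence between $N$-particle log-Sobolev inequalities and non-linear Łojasiewicz inequalities for a class of mean field systems. arXiv:2609.06574.

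\bibitem{OV} F. Otto and C. Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.} 173, 2000.

\bibitem{Racz} Z. Rácz. Nonlinear relaxation near the critical point: molecular-field and scaling theory. \emph{Phys. Rev. B} 13, 1976.

\bibitem{Sokal} A. D. Sokal. An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$. \emph{Ann. Inst. H. Poincaré A} 37, 1982.

\end{thebibliography}

\end{document}
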